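\documentclass[a4paper,leqno,10pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gr}{\mathcal{G}r}
\newcommand{\Fl}{\mathcal{F}l}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\us}{\underline{s}}

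\title[Affine Deligne-Lusztig varieties for covering groups]{The top cohomology of affine Deligne-Lusztig varieties for covering groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when an affine Deligne-Lusztig variety has non-zero cohomology with coefficients in the metaplectic local system, and we calculate the top degree and the top cohomology group. The answer extends Rapoport's dimension formula and the Chen-Zhu formula to covering groups, and is governed by the metaplectic dual group. It follows from an endoscopy theorem for the torus coverings of arbitrary affine Deligne-Lusztig varieties in the affine flag variety. The results hold for unramified groups in equal and in mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field with uniformiser $t$ and residue field $k=\mathbb F_q$ of characteristic $p$. Let $L$ be the completed maximal unramified extension of $F$ and $\sigma$ its Frobenius. We take a connected reductive group $G$ over $O_F$, with a maximal torus and a Borel subgroup $T\subset B$. We write $Y=X_*(T)$, $W$ for the Weyl group, $\rho$ for the half-sum of the positive roots and $K=G(O_L)$. The loop group $LG$, the affine Grassmannian $\Gr$ and all related spaces are taken to be perfect (\cite{Zh}, \cite{BS}). Cohomology has $\overline{\mathbb Q}_l$-coefficients, where $l\neq p$.

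A dominant $\mu\in Y$ and an element $b\in G(L)$ give the affine Deligne-Lusztig variety
\[
 X_\mu(b)=\{gK\in\Gr;\ g^{-1}b\sigma(g)\in Kt^\mu K\},
\]
with its action of $J_b=\{g\in G(L);\ g^{-1}b\sigma(g)=b\}$. Write $\nu_b$ for the dominant Newton point of $b$ and $\kappa(b)\in\pi_1(G)_\sigma$ for its Kottwitz point. Together they determine the $\sigma$-conjugacy class $[b]$. Let $\defect_G(b)$ be the difference of the $F$-ranks of $G$ and $J_b$. Three basic facts are known.
\begin{enumerate}
\item[(A)] $X_\mu(b)\ne\emptyset$ if and only if $\kappa(b)$ is the class of $\mu$ and $\nu_b$ is dominated by the $\sigma$-average of $\mu$ (see \cite{Ga}).
\item[(B)] In this case $\dim X_\mu(b)=\langle\rho,\mu-\nu_b\rangle-\frac12\defect_G(b)$. This was conjectured by Rapoport. It was proven for split groups in \cite{GHKR} and \cite{Vi}, for unramified groups by Hamacher \cite{Ha}, and in mixed characteristic by Zhu \cite{Zh}.
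\item[(C)] The number of $J_b$-orbits of top-dimensional irreducible components is $\dim V_\mu(\lambda(b))$. This was conjectured by Chen and Zhu and proven in \cite{ZZ} and \cite{Ni}.
\end{enumerate}
In (C), $V_\mu$ is the irreducible representation of the dual group with highest weight $\mu$. The element $\lambda(b)\in Y_\sigma$ is the largest one which maps to $\kappa(b)$ and whose $\sigma$-average is dominated by $\nu_b$ (\cite{HV1}). Finally, $V_\mu(\lambda)$ is the sum of the weight spaces whose weights map to $\lambda$.

Thus (B) says in which degree $H^*_c(X_\mu(b))$ ends, and (C) says that its last group is controlled by the dual group. The Langlands programme extends to covering groups, with a modified dual group (\cite{FL}, \cite{We}, \cite[\S14]{La}). We prove that the modified dual group controls the genuine cohomology of $X_\mu(b)$ in the same way.

Fix a central extension
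\[
 1\longrightarrow\Gm\longrightarrow\widehat{LG}\longrightarrow LG\longrightarrow1
\]
over $k$, a splitting over the positive loop group, and a character $\varepsilon$ of $k^\times$. One may for instance pull back the determinant extension along any representation $G\to\SL_h$ (see \cite[\S10]{BS} in mixed characteristic), or take the Kac-Moody extensions of \cite{FL}. The $\sigma$-centraliser of a lift $\hat b$ of $b$ is a central extension $\hat J_b$ of $J_b$ by $k^\times$.

For $y,y'\in Y$ and $c\in\overline k^\times$, the commutator of lifts of $t^y$ and $y'(c)$ has the form $c^{\beta(y,y')}$. Here $\beta$ is bilinear with values in $\mathbb Z[1/p]$. Put
\[
 Y^\sharp=\{y\in Y;\ \varepsilon^{\beta(y,y')}=1\text{ for all }y'\in Y\},\qquad
 n_\alpha=\text{the order of }\varepsilon^{\beta(\alpha^\vee,\alpha^\vee)/2}.
\]
Let $G^\sharp$ be the unramified group with cocharacter lattice $Y^\sharp$, coroots $n_\alpha\alpha^\vee$ and roots $\alpha/n_\alpha$ (see Lemma~\ref{lem sharp}). Its dual group is the metaplectic dual group, whose irreducible representations we denote by $V_\mu^\sharp$. For $\mu\in Y^\sharp$ there is a natural $\hat J_b$-equivariant local system $\cL_\mu$ of rank one on $X_\mu(b)$, constructed in section~\ref{sect grass}.

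By the \emph{top degree} of a non-zero graded group we mean the largest degree in which it is non-zero. Suppose that a compact open subgroup of $\hat J_b$ acts on an irreducible classical Deligne-Lusztig variety together with a rank one local system. We say that the representation of $\hat J_b$ which is compactly induced from its cohomology in the top degree is of \emph{Deligne-Lusztig type}.

\begin{theorem}\label{thm main}
Let $\mu\in Y^\sharp$ be dominant and suppose that $X_\mu(b)\neq\emptyset$.
\begin{enumerate}
\item $H^*_c(X_\mu(b),\cL_\mu)\ne0$ if and only if there is an element $b^\sharp\in G^\sharp(L)$ whose Newton point is $\nu_b$ and whose Kottwitz point is the class of $\mu$ in $\pi_1(G^\sharp)_\sigma$.
\item In this case the top degree is
\[
 d=\langle2\rho,\mu-\nu_b\rangle-\defect_{G^\sharp}(b^\sharp).
\]
\item $H^d_c(X_\mu(b),\cL_\mu)$ is pure of weight $d$. It is a direct sum of $\dim V^\sharp_\mu(\lambda(b^\sharp))$ representations of Deligne-Lusztig type.
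\end{enumerate}
\end{theorem}

In (2) the half-sum of roots is that of $G$, whereas the defect is that of $G^\sharp$. In particular $d$ can be odd. If $d=2\dim X_\mu(b)$, the multiplicity in (3) has a geometric meaning.

\begin{theorem}\label{thm components}
In the situation of Theorem~\ref{thm main}, consider the top-dimensional irreducible components of $X_\mu(b)$ on which $\cL_\mu$ is generically trivial. If $b^\sharp$ exists and has the same defect as $b$, they form $\dim V^\sharp_\mu(\lambda(b^\sharp))$ orbits under $J_b$. Otherwise there are no such components.
\end{theorem}

Both statements come from a result in the affine flag variety, Theorem~\ref{thm endoscopy}. It applies to every $X_w(b)$ and to every character of the Galois group of its natural torus covering. It expresses the non-vanishing, the top degree and the top group of the isotypic cohomology through the non-emptiness, the dimension and the components of affine Deligne-Lusztig varieties of an endoscopic group. The central extension may be trivial there. In that case the theorem concerns the depth zero coverings of $X_w(b)$, which belong to the towers considered by Ivanov \cite{Iv}.

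The guiding principle is that only the roots on which a character is trivial should matter. It is due to Lusztig \cite{Lu} for finite groups and to Savin \cite{Sa} for Iwahori-Hecke algebras of covers. It was lifted to Hecke categories in \cite{LY} and \cite{DLYZ}. Our other tool is the reduction method of Deligne and Lusztig, in the affine form of G\"ortz and He \cite{GH}, He and Nie \cite{HN} and He \cite{He}. It was applied to irreducible components in \cite{HZZ}. We use (A)--(C) for $G^\sharp$ as an input, so we do not obtain new proofs of them. We also do not determine the cohomology below the top degree.

Section~\ref{sect notation} sets up the local systems and states the endoscopy theorem. Section~\ref{sect classical} treats classical Deligne-Lusztig varieties. In section~\ref{sect decomposition} we cut $X_w(b)$ into pieces by the reduction method. Some pieces have no cohomology, and the remaining ones match the pieces of the endoscopic variety. A weight argument excludes cancellation between them. The last two sections deduce Theorems~\ref{thm main} and~\ref{thm components}.

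\section{Tame local systems: Notation and conventions}\label{sect notation}

Let $I\subset K$ be the Iwahori subgroup given by $B$, let $\Fl=LG/I$ and $\widetilde W=Y\rtimes W$. The group $\widetilde W\rtimes\langle\sigma\rangle$ acts on the apartment $V=Y\otimes\mathbb R$. It permutes the affine roots and their zero sets, the walls. We write $A$ for the alcove of $I$, $\ell$ for the length function and $\inv$ for the relative position in $\Fl$. Thus
\[
 X_w(b)=\{x\in\Fl;\ \inv(x,b\sigma x)=w\}.
\]

Let $P$ be a parahoric subgroup of $G(L)$, or of a Levi subgroup containing $T$, and let $P^+$ be its pro-unipotent radical. On $P^+$ and on $P^+\times P^+$ all line bundles are trivial and all units are constant. Hence the central extension splits uniquely over $P^+$, and likewise over congruence subgroups. By uniqueness these splittings are compatible with inclusions, conjugation and $\sigma$. So we may regard $P^+$ as a normal subgroup of the preimage $\hat P$ of $P$.

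The group $\hat P/P^+$ is the perfection of a connected reductive group, compatibly with any given lift of a $\sigma$-semilinear automorphism of the reductive quotient of $P$. Indeed, line bundles on the perfection of a variety, and isomorphisms between them, descend to the variety after being raised to a power of $p$. This power is an automorphism of the perfect group $\Gm$.

For $P=T(O_L)$ we obtain a torus $\hat T$. In the same way the normaliser of $T$ gives an extension $\hat N$ of $\widetilde W$ by $\hat T$, with fibres $\hat N_w$. An affine root $a$ defines a parahoric subgroup of a Levi subgroup of semisimple rank one. This gives a homomorphism $\SL_2\to\hat P/P^+$ and a coroot $a^\vee\colon\Gm\to\hat T$.

Put $U=I^+$ and $\widehat\Fl=\widehat{LG}/U$, which is a $\hat T$-torsor over $\Fl$. For $y,y'\in\widehat\Fl$ let $\pi(y,y')\in\hat N$ be the unique element with $y^{-1}y'\in U\pi(y,y')U$. The map $\pi$ is invariant under left translation and commutes with $\sigma$. It satisfies $\pi(y',y)=\pi(y,y')^{-1}$, and
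\begin{equation}\label{eq mult}
 \pi(y,y'')=\pi(y,y')\,\pi(y',y'')
\end{equation}
whenever the lengths of the two factors add.

A \emph{Kummer sheaf} on a torus is a multiplicative rank one local system of finite order. A non-trivial Kummer sheaf has no cohomology. The group $\widetilde W\rtimes\langle\sigma\rangle$ acts on the Kummer sheaves $\chi$ on $\hat T$ by transport of structure. For $n\in\hat N_w$, let $\cK_\chi$ be the local system on $\hat N_w$ obtained from $\chi$ through $h\mapsto hn$. Up to isomorphism it does not depend on $n$.

We call $(w,\chi)$ \emph{admissible} if $w\sigma\chi=\chi$. Put $\Phi=\hat b\sigma$, let $\hat X_w(b)\subset\widehat\Fl$ be the preimage of $X_w(b)$, and consider
\[
 \pi_w\colon\hat X_w(b)\to\hat N_w,\qquad y\mapsto\pi(y,\Phi y).
\]
This map is $\hat J_b$-invariant, and $\pi_w(yh)=h^{-1}\cdot w\sigma(h)\cdot\pi_w(y)$ for $h\in\hat T$. For an admissible pair, $\pi_w^*\cK_\chi$ therefore descends to a $\hat J_b$-equivariant local system $\cL_\chi$ on $X_w(b)$. Pullback to $\hat X_w(b)$ is fully faithful, so isomorphisms of such local systems may be constructed there. Concretely, a fibre of $\pi_w$ is a Galois covering of $X_w(b)$ with the finite group $\hat T^{w\sigma}$, and the $\cL_\chi$ correspond to the characters of this group.

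The schemes $X_w(b)$ are locally perfectly of finite type \cite{HV2}, and $H_c^i$ is the colimit over quasi-compact open subsets. A deep enough congruence subgroup of $J_b$ acts trivially on the preimage of such a subset in $\widehat\Fl$. So $H^i_c$ is a smooth representation of $\hat J_b$. Each such subset is defined over a finite field, together with its local system. Hence $H^i_c$ has a functorial weight filtration, with weights $\le i$ by \cite[3.3.4]{De}.

A \emph{decomposition} will always be a partition obtained by finitely many splittings into an open subset and its complement.

\begin{lemma}\label{lem top}
Let $\cL$ be a local system with finite monodromy on $X$.
\begin{enumerate}
\item Let $f\colon X'\to X$ be of relative dimension $m$. Suppose it is a torsor under a connected solvable group, a $G/B$-bundle, or the complement of one or two disjoint sections in a $\mathbb P^1$-bundle. Then $H_c^*(X',f^*\cL)$ vanishes if and only if $H^*_c(X,\cL)$ does. Otherwise its top degree is larger by $2m$, and the top groups agree up to the twist $(-m)$.
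\item Let $X=\bigsqcup X_j$ be a decomposition. Suppose that $H^i_c(X_j,\cL)$ vanishes for $i>d$ and is pure of weight $d$, possibly zero, for $i=d$. Then $H^i_c(X,\cL)$ vanishes for $i>d$, and $H^d_c(X,\cL)$ is a successive extension of the $H^d_c(X_j,\cL)$.
\end{enumerate}
The same holds for the invariants under a finite group acting on the situation.
\end{lemma}

\begin{proof}
In (1) the sheaves $R^jf_!\overline{\mathbb Q}_l$ are constant, and the last one is $\overline{\mathbb Q}_l(-m)$ in degree $2m$. Now use the Leray spectral sequence. In (2) the connecting maps from degree $d-1$ to degree $d$ vanish, because their sources have weights $\leq d-1$.
\end{proof}

Let $(w,\chi)$ be admissible. We call an affine root $a$, its wall and its reflection \emph{integral} for $\chi$ if $(a^\vee)^*\chi$ is trivial. Integral reflections fix $\chi$, so the group $W_\chi$ they generate permutes the integral walls. Let $A_\chi\supset A$ be the alcove cut out by these walls, and $S_\chi$ the set of reflections in its faces. Then $(W_\chi,S_\chi)$ is a Coxeter system.

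Since $\chi$ has finite order, it is fixed by a subgroup of finite index in $Y$. So every integral wall has parallel integral walls, and all irreducible factors of $W_\chi$ are affine. As $w\sigma$ permutes the integral walls, we can write uniquely
\[
 w\sigma=v\delta,\qquad v\in W_\chi,\quad\delta A_\chi=A_\chi .
\]

\begin{definition}
A \emph{model} of $(w,\chi)$ is a triple $(H,\tau,\varphi)$. Here $H$ is a connected reductive group over $O_F$, and $\tau$ is an element of length zero of its extended affine Weyl group. Moreover $\varphi$ is an isomorphism of Coxeter systems from $W_\chi$ to the affine Weyl group of $H$ such that
\[
 \varphi(\delta x\delta^{-1})=\tau\sigma(\varphi(x))\tau^{-1}\quad\text{for all }x\in W_\chi.
\]
We put $w_H=\varphi(v)\tau$.
\end{definition}

Models exist with $H$ adjoint, because every automorphism of an affine Coxeter diagram is the product of an element of length zero and an automorphism of the finite Dynkin diagram. If the extension is trivial, one may take for $H$ the adjoint group of an endoscopic group, whose roots are the $\alpha$ with $(\alpha^\vee)^*\chi$ trivial.

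Write $V=V_0\times V_1$, where $V_0$ is the common kernel of the linear parts of the integral roots and $V_1$ is its orthogonal complement for an invariant inner product. Both $W_\chi$ and $\delta$ respect this product, and $W_\chi$ acts trivially on $V_0$. The space $V_1$ with its integral walls is the geometric realisation of $(W_\chi,S_\chi)$. Thus
\begin{equation}\label{eq apartment}
 \varphi\text{ identifies }(V_1,\delta)\text{ with the apartment of }H^{\rm ad}\text{ and its automorphism }\tau\sigma.
\end{equation}

Every $\sigma$-conjugacy class $[b']$ of $H(L)$ with the same Kottwitz point as $\tau$ contains a representative of some $\varphi(x)\tau$ with $x\in W_\chi$ (\cite[\S3]{He}). We define its \emph{transfer} $\tr[b']$ to be the class in $G(L)$ of $x\delta\sigma^{-1}\in\widetilde W$.

This does not depend on $x$. Indeed, the Kottwitz point of $x\delta\sigma^{-1}$ does not depend on $x$ at all. Its Newton point is the dominant conjugate of the vector $\nu$ such that $(x\delta)^m$ is the translation by $m\nu$ for sufficiently divisible $m$. The $V_0$-component of $\nu$ is independent of $x$. By \eqref{eq apartment}, the $V_1$-component is determined by $\nu_{b'}$ up to the linear action of $W_\chi$.

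\begin{theorem}\label{thm endoscopy}
Let $(w,\chi)$ be admissible with model $(H,\tau,\varphi)$, and let $b\in G(L)$. Let $C$ be the finite set of classes $[b']$ with $X^H_{w_H}(b')\neq\emptyset$ and $\tr[b']=[b]$.
\begin{enumerate}
\item $H^*_c(X_w(b),\cL_\chi)\neq0$ if and only if $C\ne\emptyset$.
\item In this case the top degree $d$ is given by
\[
 d-\ell(w)+\langle2\rho,\nu_b\rangle=\max_{[b']\in C}\bigl(2\dim X^H_{w_H}(b')-\ell(w_H)+\langle2\rho_H,\nu_{b'}\rangle\bigr).
\]
\item $H^d_c(X_w(b),\cL_\chi)$ is pure of weight $d$ and is a direct sum of representations of Deligne-Lusztig type. The summands are indexed by the $J_{b'}$-orbits of top-dimensional irreducible components of $X^H_{w_H}(b')$, where $[b']$ runs through the classes attaining the maximum.
\end{enumerate}
\end{theorem}

\section{Classical Deligne-Lusztig varieties}\label{sect classical}

In this section $\sG$ is a connected reductive group over $\overline k$. It is equipped with a $\sigma$-semilinear automorphism $\sF$ which preserves a Borel subgroup $\sB=\sT\sU$ and the maximal torus $\sT$. We view $\sF$ as a bijective endomorphism with zero differential. It need not come from a $k$-structure, though it does on the adjoint group. In any case the Lang map is a finite \'etale Galois covering with group $\Gamma=\sG^{\sF}$. We define $\pi$, $\cK_\chi$ and integral roots as before, using $\sG/\sU$ and $\sT$. For a simple reflection $s$ we choose a representative $\dot s$ in the image of $\SL_2$.

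Let $\us=(s_1,\dots,s_m)$ be any sequence of simple reflections. A \emph{gallery} of type $\us$ is a sequence $x_0,\dots,x_m$ in $\sG/\sB$ with $\inv(x_{i-1},x_i)=s_i$. For lifts $y_i\in\sG/\sU$, the product
\[
 \Pi=\pi(y_0,y_1)\cdots\pi(y_{m-1},y_m)
\]
depends only on the gallery and on $y_0$ and $y_m$.

Let $X_{\us}$ be the variety of galleries with $x_m=\sF x_0$. Let $\chi$ be a Kummer sheaf on $\sT$, put $\chi_i=s_i\cdots s_1\chi$, and assume that $\chi_m=\sF\chi$. Taking $y_m=\sF y_0$, the sheaf $\Pi^*\cK_\chi$ descends to a $\Gamma$-equivariant local system $\cL$ on $X_{\us}$. We call the index $i$ \emph{integral} if $s_i$ is integral for $\chi_{i-1}$. In that case $\chi_i=\chi_{i-1}$. So deleting integral letters preserves our assumption and the status of the remaining letters.

\begin{proposition}\label{prop classical}
If $\us$ has $r$ integral indices, then $H^*_c(X_{\us},\cL)$ is non-zero and has top degree $m+r$. Its top group is pure of weight $m+r$.
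\end{proposition}

This is close to the results of \cite[Ch.~3]{Lu}. Since our $\sF$ is slightly more general, we give a direct proof, on the pattern of the orthogonality relations in \cite[\S6]{DL}.

\begin{lemma}\label{lem pair}
Let $\us,\us'$ be two such sequences for the same $\chi$, with lengths $m,m'$ and with $r,r'$ integral indices. Put $D=m+m'+r+r'$. Then
\[
 H^i_c(X_{\us}\times X_{\us'},\cL\boxtimes\cL^{-1})^\Gamma
\]
vanishes for $i>D$ and is pure of weight $D$ for $i=D$. If $\us=\us'$, it is non-zero for $i=D$.
\end{lemma}

\begin{proof}
Decompose the product according to $z=\inv(x_0,x_0')$. Fix a representative $n$ of $z$, and put $n_1=\sF(n)$ and $\sB_z=\sB\cap n\sB n^{-1}$. Let $S(\us,\us',n)$ be the variety of triples consisting of an element $h\in\sG$, a gallery of type $\us$ from $\sB$ to $h\sB$, and a gallery of type $\us'$ from $n\sB$ to $hn_1\sB$. The lifts $\sU,h\sU,n\sU,hn_1\sU$ of the end points define the products $\Pi$ and $\Pi'$. Put
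\[
 \cM=\Pi^*\cK_\chi\otimes\Pi'^*\cK_\chi^{-1}.
\]

The choices of $g\in\sG$ with $(x_0,x_0')=(g\sB,gn\sB)$ form a $\sB_z$-torsor over the piece indexed by $z$. Translating by $g^{-1}$ and putting $h=g^{-1}\sF(g)$ exhibits this space as a $\Gamma$-torsor over $S(\us,\us',n)$. The pullbacks of $\cL\boxtimes\cL^{-1}$ and of $\cM$ agree. By Lemma~\ref{lem top} it therefore suffices to study $H^*_c(S(\us,\us',n),\cM)$, with degrees and weights lowered by $2\dim\sB_z$.

We remove the letters one by one, keeping $n_1$ fixed. Let $s=s_1$ have root $a$, and let $\us''$ be the rest of $\us$. We denote the root subgroups by $u_{\pm a}$.

If $sz>z$, write $x_1=u_a(c)\dot s\sB$ with $c\in\mathbb A^1$. As $u_a(c)$ fixes $n\sU$, translation by $(u_a(c)\dot s)^{-1}$ gives
\[
 S(\us,\us',n)\cong\mathbb A^1\times S(\us'',\us',\dot s^{-1}n).
\]
If $sz<z$, then either $x_1=\dot s\sB$, or $x_1=u_{-a}(c)\sB$ with $c\neq0$. Now $u_{-a}(c)$ fixes $n\sU$, and translation gives a decomposition
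\[
 S(\us,\us',n)\cong S(\us'',\us',\dot s^{-1}n)\ \sqcup\ \bigl(\Gm\times S(\us'',\us',n)\bigr).
\]
We call these three possibilities an ascent, a descent and a fold.

In the first two cases $\pi(y_0,y_1)=\dot s$. So $\cM$ is the pullback of the analogous sheaf on the smaller space, formed with $\chi_1$ in its first factor. For a fold we have $\pi(y_0,y_1)=a^\vee(\pm c^{-1})\dot s$, so there is an extra factor $(a^\vee)^*\chi^{-1}$ on $\Gm$. Hence a fold at a non-integral index has no cohomology. The letters of $\us'$ are removed in the same way, and act on $z$ from the right.

When no letters are left, the space is empty unless the current relative position is $\sF(z)$. In that case it is $\sB_{\sF(z)}$, and $\cM$ comes from the Kummer sheaf $\sF\chi\otimes\sF(z\chi)^{-1}$ on $\sT$. So every piece with non-zero cohomology has the form
\[
 \mathbb A^e\times\Gm^f\times\sB_{\sF(z)}
\]
with trivial $\cM$, where $e$ counts the ascents and $f\le r+r'$ counts the folds. Since $\ell(\sF(z))=\ell(z)$, there are also $e$ descents. Therefore $2(e+f)=m+m'+f\le D$. By Lemma~\ref{lem top}(2) this proves the vanishing and the purity.

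For the last claim we need one piece with $f=2r$. Let $z$ be the longest element of the group $W_\chi$ generated by the integral reflections. It fixes $\chi$. Consider the following property of the current relative position: it maps the positive integral roots of the current second character onto the negative integral roots of the current first character. This holds at the start, and it is preserved by ascents and descents at non-integral indices. It guarantees that a fold is possible at every integral index, and such a fold changes neither the position nor the characters.

So we may fold at exactly the integral indices. The final position is $u_0^{-1}zu_0$, where $u_0$ is the product of the non-integral letters. It lies in $W_{\sF\chi}$ and makes all positive integral roots negative. Hence it equals $\sF(z)$, and the piece has the required form.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop classical}]
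Replacing $\sG$ by $\sG^{\rm sc}\rtimes\sT$ changes neither $X_{\us}$ nor $\cL$. So we may assume that the derived group is simply connected.

Allowing $x_{i-1}=x_i$ gives a smooth projective compactification of $X_{\us}$. Its boundary is a normal crossing divisor, the union of the $D_i=\{x_{i-1}=x_i\}$ (see \cite[9.11]{DL}, whose proof does not use that $\us$ is reduced). On the space of all lifts $y_i$, the sheaf $\cL$ is the tensor product of the sheaves $\pi(y_{i-1},y_i)^*\cK_{\chi_{i-1}}$.

Let $\mathsf P$ be the minimal parabolic subgroup of $s_i$, with root $a$. On its big cell, $\pi\dot s_i^{-1}$ is the product of $a^\vee(f)^{-1}$ with a morphism $\mathsf P\to\sT$, where $f$ is an equation of $\sB$. If $i$ is not integral, $\cL$ thus has non-trivial tame monodromy along $D_i$. If $i$ is integral, the $i$-th factor is pulled back along $\mathsf P\to\sT/a^\vee(\Gm)$ and extends across $D_i$.

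Let $X^+$ be the complement of the $D_i$ with non-integral $i$. We have shown that $\cL$ extends to $X^+$. The strata of $X^+$, with their local systems, are those of the sequences obtained by deleting integral letters. Along the rest of the boundary, the extension by zero agrees with the derived direct image. So $H^i_c(X^+,\cL)=H^i(X^+,\cL)$ is pure of weight $i$.

Poincar\'e duality and the hard Lefschetz theorem for pure perverse sheaves \cite[5.4.10]{BBD} show that $H_c^i(X^+,\cL^{-1})$ and $H_c^i(X^+,\cL)$ are dual representations of $\Gamma$. Hence the top degree of $H^*_c(X^+\times X^+,\cL\boxtimes\cL^{-1})^\Gamma$ is twice that of $H^*_c(X^+,\cL)$. By Lemmas~\ref{lem pair} and~\ref{lem top}(2), the former is $2(m+r)$.

By induction on $r$, the cohomology of $X^+\setminus X_{\us}$ lies in degrees $\le m+r-2$. So $X_{\us}$ and $X^+$ have the same compactly supported cohomology in degrees $\ge m+r$.
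\end{proof}

\section{Decomposition of $X_w(b)$}\label{sect decomposition}

We first follow the local system through one step of the reduction method. For the underlying varieties this step is in \cite[\S2.5]{GH}.

\begin{lemma}\label{lem step}
Let $(w,\chi)$ be admissible, let $s$ be a simple affine reflection, and put $w'=sw\sigma(s)$.
\begin{enumerate}
\item If $\ell(w')=\ell(w)$ and $w'\ne w$, then $(X_w(b),\cL_\chi)\cong(X_{w'}(b),\cL_{s\chi})$.
\item If $\ell(w')=\ell(w)-2$, then $X_w(b)=X^0\sqcup X^1$. Here $X^0$ is closed and is an $\mathbb A^1$-bundle over $X_{w'}(b)$, and $X^1$ is a $\Gm$-bundle over $X_{sw}(b)$. On $X^0$ the sheaf $\cL_\chi$ is the pullback of $\cL_{s\chi}$.
\item In case (2), if $s$ is integral for $\chi$, then $\cL_\chi|_{X^1}$ is the pullback of the sheaf $\cL_\chi$ on $X_{sw}(b)$. Otherwise $H^*_c(X^1,\cL_\chi)=0$.
\end{enumerate}
All maps and isomorphisms are $\hat J_b$-equivariant.
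\end{lemma}

\begin{proof}
In (1) we have $sw<w$ or $sw'<w'$, and the statement is symmetric. So we may assume $sw<w$ throughout. For $x\in X_w(b)$ let $x'$ be the unique point with $\inv(x,x')=s$ and $\inv(x',\Phi x)=sw$. For a lift $y$ of $x$, let $y'$ be the lift of $x'$ with $\pi(y,y')=\dot s$. Then
\[
 \pi(y,\Phi y)=\dot s\,\pi(y',\Phi y),\qquad\pi(\Phi y,\Phi y')=\sigma(\dot s).
\]
In case (1), the map $x\mapsto x'$ is an isomorphism of perfect schemes onto $X_{w'}(b)$, and \eqref{eq mult} gives
\begin{equation}\label{eq shift}
 \pi(y,\Phi y)=\dot s\,\pi(y',\Phi y')\,\sigma(\dot s)^{-1}.
\end{equation}
This identifies the local systems.

In case (2), let $x''$ be the point with $\inv(x',x'')=w'$ and $\inv(x'',\Phi x)=\sigma(s)$. Let $X^0$ be the locus where $x''=\Phi x'$. There $x'\in X_{w'}(b)$, and $x$ can be any other point of the line of type $s$ through $x'$. Formula \eqref{eq shift} again follows from \eqref{eq mult}. On the complement $X^1$ we have $x'\in X_{sw}(b)$. The point $x''$ is determined by $x'$, and $x$ can be any point of the same line except $x'$ and $\Phi^{-1}x''$. This proves (2).

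For (3), let $a$ be the root of $s$, and let $y''$ be the lift of $x''$ with $\pi(\Phi y,y'')=\sigma(\dot s)$. After a translation, $\Phi y$, $\Phi y'$ and $y''$ are the images of vectors $v_1,v_2,v_3$ in the base affine space $\mathbb A^2\setminus\{0\}$ of the group $\SL_2$ attached to $\sigma a$. In this space
\[
 \pi(v,v')=\sigma(\dot s)\,(\sigma a)^\vee(\det(v,v')),
\]
and we have $\det(v_1,v_2)=\det(v_1,v_3)=1$.

Put $c=\det(v_2,v_3)$, so that $v_2-v_3=cv_1$. This is the difference of $\Phi x'$ and $x''$ in the affine coordinate, unique up to translation, which $\Phi y$ defines on their line. So $c$ is a $\hat J_b$-invariant unit on the preimage of $X^1$. It satisfies $\pi(y'',\Phi y')=\pi(y'',\Phi y)(\sigma a)^\vee(c)$. Multiplying on the left by $\pi(y',y'')$ and using \eqref{eq mult}, we get
\[
 \pi(y,\Phi y)=\dot s\,\pi(y',\Phi y')\,(\sigma a)^\vee(c)^{-1}.
\]

Since $w^{-1}\chi=\sigma\chi$, the sheaf $\pi_w^*\cK_\chi$ is the tensor product of the pullback of $\pi_{sw}^*\cK_{s\chi}$ with the pullback of the Kummer sheaf $((\sigma a)^\vee)^*\sigma\chi$ along $c^{-1}$. This Kummer sheaf is trivial exactly when $s$ is integral, and then $s\chi=\chi$. This proves the first claim.

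If we fix $y'$, we may take $v_2=(1,0)$, $v_1=(z,-1)$ and $v_3=(0,1/z)$. So $c=1/z$ is a coordinate on the fibre. For non-integral $s$ the restriction of $\cL_\chi$ to every fibre is therefore a non-trivial Kummer sheaf, and the cohomology vanishes.
\end{proof}

Next we describe where the reduction ends. Let $\nu$ be the vector such that a power $(w\sigma)^m$ is the translation by $m\nu$, and put
\[
 \Min(w\sigma)=\{e\in V;\ w\sigma(e)=e+\nu\}.
\]
We call $w$ \emph{terminal} if the closure of $A$ contains a point $e\in\Min(w\sigma)$ such that every wall through $e$ contains $\Min(w\sigma)$. We use two known facts.
\begin{enumerate}
\item[(i)] Every $w$ can be moved to a terminal element by finitely many steps $w\mapsto sw\sigma(s)$, none of which increases the length (\cite[\S2]{HN}).
\item[(ii)] Let $x\in\widetilde W$ be $\sigma$-straight, that is, $\ell((x\sigma)^m)=m\ell(x)$ for all $m\geq 1$. Then $I\dot xI$ is a single orbit under $\sigma$-conjugation by $I$ (\cite[Prop.~4.5]{He}, whose proof works in either characteristic).
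\end{enumerate}
The geometry in the next lemma is that of \cite[Thm.~4.8]{He}.

\begin{definition}
A $J_b$-stable locally closed subset $Z\subset X_w(b)$ is \emph{acyclic} if $H^*_c(Z,\cL_\chi)=0$. It is \emph{elementary of degree $d$} if $J_b$ is transitive on its irreducible components, the top degree of $H^*_c(Z,\cL_\chi)$ is $d$, and the top group is pure of weight $d$ and of Deligne-Lusztig type.
\end{definition}

\begin{lemma}\label{lem terminal}
Let $(w,\chi)$ be admissible with $w$ terminal. Let $r$ be the number of integral walls which contain $\Min(w\sigma)$ and separate $A$ from $wA$. Then $X_w(b)$ is empty unless $[b]=[\dot w]$. In that case it is elementary of degree $\ell(w)-\langle2\rho,\nu_b\rangle+r$.
\end{lemma}

\begin{proof}
Let $e$ be as above, let $P\supset I$ be its parahoric subgroup and $W_e$ the Weyl group of $P$. The walls through $e$ are those containing $\Min(w\sigma)$. So they are parallel to $\nu$ and are permuted by $w\sigma$. Write $w=ux$, where $u\in W_e$ and $x\sigma$ preserves the $W_e$-chamber containing $A$.

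A wall separates $A$ from $(x\sigma)^mA$ if and only if it separates $e$ from $e+m\nu$. Hence $x$ is $\sigma$-straight, of length $\langle2\rho,\nu_{\rm dom}\rangle$. Moreover $\ell(w)=\ell(u)+\ell(x)$, and $r$ is the number of integral indices in a reduced word for $u$.

Let $M$ be the centraliser of $\nu$ and $P_M=P\cap M(L)$. Then $P=P^+P_M$, and the map $\sF(g)=\dot x\sigma(g)\dot x^{-1}$ preserves $P_M$ and $I\cap M(L)$. Every element of $I\dot wI\subset P\dot x\sigma(P)$ is $\sigma$-conjugate under $P$ to an element of $P\dot x$. By Lang's theorem for the reductive quotient of $P_M$ we can move it into $P^+\dot x$, and by (ii) to $\dot x$.

This proves the first claim, and we may take $b=\dot x$. It also shows that $X_w(b)$ is the disjoint union of the translates of $X^P=X_w(b)\cap P/I$, indexed by $J_b/(J_b\cap P)$. These are closed, and a bounded set meets only finitely many of them. So they are also open.

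Let $\sG=\hat P/P^+$, with the automorphism $\sF$ induced by conjugation by $\hat b\sigma$ on $\hat P_M$. For $g\in\hat P_M$ we have $g^{-1}\hat b\sigma(g)=g^{-1}\sF(g)\hat b$, and $\hat b^{-1}(U\cap M(L))\hat b\subset U$. Hence
\[
 \pi(y,\Phi y)=\pi(y,\sF y)\,\hat b\qquad\text{for }y\in\hat P/U=\sG/\sU .
\]
So $(X^P,\cL_\chi)$ is the pair of section~\ref{sect classical} for a reduced word of $u$. By Proposition~\ref{prop classical} its top degree is $\ell(u)+r$, and its top group is pure of that weight. The cohomology of $X_w(b)$ is compactly induced from that of $X^P$.

It remains to see that $X^P$ is irreducible. By \cite{BR} this holds unless $u$ lies in a proper $\sF$-stable standard parabolic subgroup of $W_e$. In that case, let $f$ be the sum of the fundamental coweights of $W_e$ for the simple roots outside this subgroup. The linear part of $w\sigma$ would fix $f$. Then $e+f$ would lie in $\Min(w\sigma)$ without lying on all walls through $e$, a contradiction.
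\end{proof}

\begin{proposition}\label{prop decomposition}
Let $(w,\chi)$ be admissible with model $(H,\tau,\varphi)$. There exist
\begin{itemize}
\item a decomposition of $X_w(b)$ into acyclic and elementary pieces,
\item for every $[b']$ with $\tr[b']=[b]$, a decomposition of $X^H_{w_H}(b')$ into non-empty $J_{b'}$-stable pieces, each with a single orbit of irreducible components,
\end{itemize}
and a bijection $Z\mapsto Z'$ from the elementary pieces to all the pieces of the second kind. If $Z'\subset X^H_{w_H}(b')$, then
\begin{equation}\label{eq degree}
 \deg Z-\ell(w)+\langle2\rho,\nu_b\rangle=2\dim Z'-\ell(w_H)+\langle2\rho_H,\nu_{b'}\rangle.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $\ell(w)$ and then on the number of steps in (i), for all $\chi$ and all models at once. The two preceding lemmas also apply to $H$, with the trivial extension and the trivial Kummer sheaf. In that case all walls are integral, and the degree of an elementary piece is twice its dimension.

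Suppose that $w$ is terminal. The set $\Min(w\sigma)$ is the product of the corresponding sets in $V_0$ and $V_1$. By \eqref{eq apartment}, $w_H$ is therefore terminal, and the number $r$ of Lemma~\ref{lem terminal} is the same for $w$ and $w_H$. Also $\tr[\dot w_H]=[\dot w]$. So either there are no pieces on either side, or there is one on each side and both sides of \eqref{eq degree} equal $r$.

Otherwise let $w'=sw\sigma(s)\neq w$ be the first step in (i). By Lemma~\ref{lem top}(1), pullback along the bundles of Lemma~\ref{lem step} preserves acyclic and elementary pieces, and raises the degree by two.

\emph{Case 1: $s$ is not integral.} Then $sA\subset A_\chi$, and thus $sA_\chi=A_{s\chi}$. Conjugation by $s$ carries $(W_\chi,S_\chi,\delta,v)$ to the corresponding data for $(w',s\chi)$. This gives a model of $(w',s\chi)$ with the same group $H$, the same transfer map, and $w'_H=w_H$.

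If $\ell(w')=\ell(w)$, we conclude by Lemma~\ref{lem step}(1). If $\ell(w')=\ell(w)-2$, we take $X^1$ as an acyclic piece and pull back the decomposition of $X_{w'}(b)$ to $X^0$. Both the degree and the length grow by two, and nothing changes for $H$.

\emph{Case 2: $s$ is integral.} Then $s\in S_\chi$ and $s\chi=\chi$. Put $s_H=\varphi(s)$. The given model also serves for $(sw,\chi)$ and $(w',\chi)$, with
\[
 (sw)_H=s_Hw_H,\qquad w'_H=s_Hw_H\sigma(s_H).
\]
We have $sw<w$ if and only if the wall of $s$ separates $A$ from $w\sigma A$. As this wall is integral, that is equivalent to its separating $A_\chi$ from $vA_\chi$, which means $s_Hw_H<w_H$. The same argument with $(sw\sigma)^{-1}A$ shows that $w'<sw$ if and only if $w'_H<s_Hw_H$.

So $(w,s)$ and $(w_H,s_H)$ fall under the same case of Lemma~\ref{lem step}. On both sides we pull back the decompositions given by induction. The two sides of \eqref{eq degree} then change by the same amount.
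\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm endoscopy}]
Take the decompositions of Proposition~\ref{prop decomposition}. If $C$ is empty, all pieces of $X_w(b)$ are acyclic. Otherwise let $d$ be the largest degree of an elementary piece. By \eqref{eq degree} it is given by the formula in (2), and the pieces of degree $d$ correspond to the orbits described in (3).

By Lemma~\ref{lem top}(2), $d$ is the top degree, and $H_c^d(X_w(b),\cL_\chi)$ is a successive extension of the top groups of these pieces. A representation which is compactly induced from a compact open subgroup is projective among smooth representations. So the extension splits.
\end{proof}

\section{Passage to the affine Grassmannian}\label{sect grass}

We now use the splitting over the positive loop group, which gives $\hat T=T\times\Gm$. Let $\chi$ be trivial on $T$ and equal to the Kummer sheaf of $\varepsilon$ on $\Gm$. It is fixed by $W$, and by $\sigma$ because $\varepsilon^{q-1}=1$. By the definition of $\beta$, the translation $t^y$ fixes $\chi$ if and only if $y\in Y^\sharp$. So $(w,\chi)$ is admissible for all $w\in Y^\sharp\rtimes W$.

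\begin{lemma}\label{lem sharp}
For every root $\alpha$ we have $\beta(\alpha^\vee,\alpha^\vee)/2\in\mathbb Z[1/p]$. The affine root $\alpha+m$ is integral for $\chi$ if and only if $n_\alpha$ divides $m$. The data defining $G^\sharp$ form a root datum, with affine Weyl group $W_\chi$ and base alcove $A_\chi$.
\end{lemma}

\begin{proof}
The coroot of $\alpha+m$ has the form $(\alpha^\vee,f(m))$ with $f(m)\in\mathbb Z[1/p]$, and $f(0)=0$ because of the splitting. The reflection in $\alpha+m$ sends $\alpha+m-1$ to $-(\alpha+m+1)$. On coroots this reads $f(m+1)=2f(m)-f(m-1)$, so $f(m)=mf(1)$. The translation by $\alpha^\vee$ sends $\alpha$ to $\alpha\pm2$, so $2f(1)=\pm\beta(\alpha^\vee,\alpha^\vee)$. This proves the first two claims.

The translation by $n_\alpha\alpha^\vee$ lies in $W_\chi$ and thus fixes $\chi$. Hence $n_\alpha\alpha^\vee\in Y^\sharp$. The lattice $Y^\sharp$ permutes the integral walls, so $\alpha/n_\alpha$ takes integral values on it. The resulting reflections are those of $W$, and all data are stable under $W$ and $\sigma$. The last claim follows.
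\end{proof}

Let $\mu\in Y^\sharp$ be dominant and consider the $\Gm$-torsor $\widehat\Gr=\widehat{LG}/K$ over $\Gr$. The stabiliser of $t^\mu K$ in $K$ is connected. It acts on the fibre by a character whose restriction to $T$ is $\pm\beta(\mu,\cdot)$. The characters of the stabiliser form a saturated subgroup of those of $T$, so this character is divisible by the order of $\varepsilon$. Hence the preimage of $Kt^\mu K/K$ in $\widehat\Gr$ carries a $K$-equivariant rank one local system which restricts to the Kummer sheaf of $\varepsilon$ on the fibres. It is unique up to isomorphism, and it is the one used in the twisted Satake equivalence \cite{FL}.

We regard it as a local system on the pairs in $\widehat\Gr\times\widehat\Gr$ of relative position $\mu$, and pull it back along $y\mapsto(y,\Phi y)$. Scaling $y$ by $c$ scales $y^{-1}\Phi y$ by $c^{q-1}$. So the pullback descends to a $\hat J_b$-equivariant local system on $X_\mu(b)$. This is $\cL_\mu$.

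\begin{proof}[Proof of Theorem~\ref{thm main}]
Let $X\subset\Fl$ be the preimage of $X_\mu(b)$. It is a $G/B$-bundle over $X_\mu(b)$, and it decomposes into the $X_w(b)$ with $w\in Wt^\mu W$. On $X_w(b)$ the pullback of $\cL_\mu$ is $\cL_\chi$. Indeed, both come from $U$-equivariant local systems on $U\hat N_wU/U$, and both of these restrict to $\cK_\chi$ on $\hat N_w$.

Let $\tau\in Y^\sharp\rtimes W$ be the element of length zero for $G^\sharp$ in the coset $W_\chi t^\mu$. By Lemma~\ref{lem sharp}, $(G^\sharp,\tau,\mathrm{id})$ is a model for all these $w$, with $w_H=w$. The transfer preserves Newton points, and $\kappa(b)$ is the class of $\mu$ by (A). So $[b^\sharp]$, if it exists, is the only class with transfer $[b]$. If it does not exist, then $X$ is acyclic by Proposition~\ref{prop decomposition}, and so is $X_\mu(b)$.

Suppose that $b^\sharp$ exists. The rational dominance orders of $G$ and $G^\sharp$ agree, so $X^{G^\sharp}_\mu(b^\sharp)$ is non-empty by (A). Let $X^\sharp$ be its preimage in the affine flag variety of $G^\sharp$. We write $\ell^\sharp$ and $\rho^\sharp$ for the length and the half-sum of positive roots of $G^\sharp$.

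The difference $\ell(w)-\ell^\sharp(w)$ counts the non-integral walls separating $A$ from $wA$. None of them passes through a point of $Y^\sharp$, so they are the non-integral walls separating $0$ from $w(0)$. Their number is therefore constant on $Wt^\mu W$, and taking $w=t^\mu$ shows that it is $\langle2\rho-2\rho^\sharp,\mu\rangle$.

Proposition~\ref{prop decomposition}, applied to all $w$ in the double coset, now gives a bijection between the elementary pieces $Z$ of $X$ and the pieces $Z'$ of $X^\sharp$. It satisfies
\begin{equation}\label{eq final}
 \deg Z=2\dim Z'+\langle2\rho-2\rho^\sharp,\mu-\nu_b\rangle .
\end{equation}
The flag varieties of $G$ and $G^\sharp$ have the same dimension. By (B) for $G^\sharp$, the maximum of \eqref{eq final} is
\[
 2\dim G/B+\langle2\rho,\mu-\nu_b\rangle-\defect_{G^\sharp}(b^\sharp).
\]
The pieces attaining it correspond to the $J_{b^\sharp}$-orbits of top-dimensional components of $X^\sharp$, and hence of $X_\mu^{G^\sharp}(b^\sharp)$. By (C) there are $\dim V^\sharp_\mu(\lambda(b^\sharp))$ of them. We conclude by Lemma~\ref{lem top} and by projectivity, as in the proof of Theorem~\ref{thm endoscopy}.
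\end{proof}

\section{Irreducible components}

\begin{proof}[Proof of Theorem~\ref{thm components}]
We may replace $X_\mu(b)$ by the $G/B$-bundle $X$ over it. Let $D=\dim X$. The $D$-dimensional components of $X$ are the closures of the $D$-dimensional components of its pieces.

For a piece $Z$, the group $H^{2D}_c(Z,\cL_\mu)$ is a direct sum of lines, one for each $D$-dimensional component on which $\cL_\mu$ is generically trivial. So such components occur exactly in the elementary pieces of degree $2D$, and each of these pieces contributes one $J_b$-orbit.

If $b^\sharp$ does not exist, there are no elementary pieces. If it exists, then by (B) and the proof of Theorem~\ref{thm main} the largest degree of an elementary piece is
\[
 2D+\defect_G(b)-\defect_{G^\sharp}(b^\sharp).
\]
This is at most $2D$, and it is attained by $\dim V^\sharp_\mu(\lambda(b^\sharp))$ pieces. The theorem follows.
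\end{proof}

We end with two examples. In both, $G=\SL_h$ carries the determinant extension, $\varepsilon$ has order $n$, and $b=1$. Then $n_\alpha=n$ for every root $\alpha$.

\begin{example}
Let $n$ be prime to $h$. Then $Y^\sharp=nY$ and $G^\sharp\cong\SL_h$. For dominant $\mu\in Y$, the variety $X_{n\mu}(1)$ has $\dim V_{n\mu}(0)$ orbits of top-dimensional components. The local system $\cL_{n\mu}$ is generically trivial on exactly $\dim V_\mu(0)$ of them.
\end{example}

\begin{example}
Let $n=h\geq 2$. Then $Y^\sharp$ is $h$ times the coweight lattice, and $G^\sharp=\PGL_h$. The cocharacter $\mu=(h-1,-1,\dots,-1)$ is minuscule for $G^\sharp$, and $b^\sharp$ is superbasic with defect $h-1$. Although $X_\mu(1)$ has dimension $h(h-1)/2$, the cohomology of $\cL_\mu$ ends in degree $(h-1)^2$.

For $h=2$ the variety is a disjoint union of copies of $\mathbb P^1\setminus\mathbb P^1(k)$. Its only cohomology group is $H^1_c$. This group is compactly induced from the cuspidal Deligne-Lusztig representation of $\SL_2(k)$ attached to the quadratic character of the non-split torus.
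\end{example}

\end{document}
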